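\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand\Pp{\mathbb{P}}
\newcommand\Aa{\mathbb{A}}
\newcommand\Qq{\mathbb{Q}}
\newcommand\Zz{\mathbb{Z}}
\newcommand\Ll{\mathbb{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\fm{\mathfrak{m}}
\newcommand\RV{\mathrm{RV}}
\newcommand\rv{\mathrm{rv}}
\newcommand\ad{\mathrm{ad}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Spf{\operatorname{Spf}}
\newcommand\Pic{\operatorname{Pic}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Tilts of rational varieties]{Tilts of rational varieties and the failure of the approximation lemma}
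\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth projective variety of dimension at least three over \(\mathbb{C}_p\) has a blow-up whose tilt cannot be approximated by algebraic varieties, in any projective embedding. In particular, approximation fails for a smooth rational threefold.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime \(p\). The tilt \(F\) of \(C=\mathbb{C}_p\) is a complete algebraically closed valued field of characteristic \(p\), which comes with a multiplicative map \(x\mapsto x^\sharp\) onto \(C\). Applying this map to each coordinate, we obtain a map
\[\sharp:\Pp^n(F)\longrightarrow\Pp^n(C).\]
The preimage of a subvariety \(W\subseteq\Pp^n_C\) is its \emph{tilt}. As \(\sharp\) is not additive, the tilt is usually far from algebraic. Let us call \(W\) \emph{approximable} if, for every \(\epsilon>0\), some closed subvariety of \(\Pp^n_F\) of the same dimension as \(W\) is sent by \(\sharp\) into the \(\epsilon\)-neighborhood of \(W\).

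Scholze proves in~\cite{Sch} that complete intersections are approximable, and this is the only use of that hypothesis in his proof of the weight monodromy conjecture for them. His method was carried over to abelian varieties by Wear~\cite{Wear} and to \(p\)-adic cohomology by Binda, Kato and Vezzani~\cite{BKV}. Approximating arbitrary varieties was the original aim of Rideau-Kikuchi, Scanlon and Simon~\cite[Section~5.3]{RKSS}. From their bi-interpretation they obtain approximations by definable sets, and they leave open whether varieties can be used instead.

For the weight monodromy conjecture, much less would be enough. The cohomology of a smooth variety is, up to a shift and a twist, a summand of the cohomology of the blow-up of a projective space along it. It would therefore suffice to approximate \emph{rational} varieties. There is some reason for hope here. The obstruction found by van Dobben de Bruyn~\cite{vDdB} to dominating a variety by one coming from another characteristic lives in the fundamental group, and rational varieties are simply connected.

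We show that approximation fails for rational varieties, and indeed in every birational class of dimension at least three.

\begin{thm}
\label{main}
Let \(V\) be a smooth projective variety over \(C\) of dimension at least three and let \(v\in V(C)\). There is a sequence of blow-ups \(W\to V\), along smooth centers lying over \(v\), such that \(W\) is not approximable in any projective embedding. If \(V\) and \(v\) are defined over \(\overline{\Qq}\), then \(W\) can be chosen to be as well.
\end{thm}

The reason is that approximations remember much more than one asks of them. Call a smooth irreducible divisor \(D\subseteq W\) \emph{exceptional} if its conormal bundle is ample. We prove (Theorem~\ref{persist}) that when \(\dim W\geq3\), every good enough approximation of \(W\) carries an actual algebraic divisor which approximates \(D\) and has the expected cohomology class. Thus approximability passes to exceptional divisors. By arranging many exceptional divisors in a threefold, we force a surface in characteristic \(p\) to contain a prescribed configuration of curves. We choose a configuration from which one can extract a nontrivial \(p\)-th root of unity, and \(F\) has none.

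Several of our ingredients are adapted from elsewhere. The contraction in Section~\ref{sec:exc} is modeled on the theory of strongly pseudoconvex spaces and their deformations~\cite{Grauert,Riem}, and we use Mumford's negativity argument~\cite{Mumford}. The decisive cohomological input is the rigid analytic Artin vanishing theorem of Bhatt and Mathew~\cite{BM}. The passage from disjoint divisors to fibrations by way of the Albanese map comes from~\cite{Totaro,BPS}. Detecting the characteristic by a configuration of lines, and storing a configuration in a blow-up, are familiar from work on non-liftable varieties, in particular~\cite{vDdB,AZ}.

We do not settle the weight monodromy conjecture. It holds for the rational threefold that we construct, so our result limits the method and casts no doubt on the conjecture. Nor do we determine which rational surfaces are approximable. Finally, our configuration degenerates modulo \(p\), and we do not know whether Theorem~\ref{main} can be made compatible with good reduction.

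This paper is organized as follows. In Section~\ref{sec:tilt} we set up approximations and transport line bundles to them. Section~\ref{sec:exc}, on exceptional divisors, contains the main argument. In Section~\ref{sec:config} we describe the configuration of curves and show that it does not exist in characteristic \(p\). In Section~\ref{sec:cons} we deduce Theorem~\ref{main}.

\section{Some tilting}
\label{sec:tilt}

Varieties are integral and projective, a \emph{form} is a homogeneous polynomial, and \(\ell\neq p\) is a fixed prime. The fields \(C\) and \(F\) have the same residue field \(k=\overline{\mathbb{F}}_p\). Choose \(t\in F\) with \(t^\sharp=p\). The algebraic closure \(F_1\) of \(k((t))\) in \(F\) is dense in \(F\). The map \(\sharp\) preserves norms and induces an isomorphism
\[F^\times/(1+\fm_F)\cong C^\times/(1+\fm_C).\]
We write \(\RV\) for this uniquely \(p\)-divisible group and \(\rv(x)\) for the class of \(x\) in it. Small constants \(\delta,\epsilon,\eta\) are taken in \(|C^\times|\cap(0,1)\), and \(q\) is always a power of \(p\).

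\subsection{Approximations}

Points of projective space are written in \emph{primitive} coordinates, meaning that \(\|x\|:=\max_i|x_i|=1\). So \(|f(x)|\) is well defined for any form \(f\). We use the ultrametric \(d(x,y)=\max_{i,j}|x_iy_j-x_jy_i|\). The following is a standard consequence of the Nullstellensatz and Hensel's lemma.

\begin{fact}
\label{loj}
Let \(f_1,\ldots,f_s\) be forms over \(C\) with common zero set \(W\). If \(W\) is empty, then \(\max_i|f_i|\) is bounded below by a positive constant. If \(W\) is a smooth variety, then for every \(\epsilon\) there is a \(\delta\) such that every \(x\) with \(\max_i|f_i(x)|\leq\delta\) lies within \(\epsilon\) of a point of \(W(C)\).
\end{fact}

Our only input from the theory of perfectoid spaces is the approximation lemma for a single form.

\begin{fact}[{\cite[Lemma~6.5]{Sch}}]
\label{scholze}
Let \(f\) be a form of degree \(d\) over \(C\) and let \(\delta>0\). There are \(q\) and a form \(g\) of degree \(qd\) over \(F_1\) such that \(f^\flat:=g^{1/q}\) satisfies
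\[|f(z^\sharp)-f^\flat(z)^\sharp|<\max\{|f(z^\sharp)|,\delta\}\]
for every primitive \(z\in F^{n+1}\).
\end{fact}

In~\cite{Sch}, \(f^\flat\) is a convergent series in fractional powers of the variables. The inequality survives any small perturbation of \(f^\flat\), which lets us truncate the series and move its coefficients into \(F_1\).

\begin{defn}
Let \(W\subseteq\Pp^n_C\) be a smooth variety and \(h:Y\to\Pp^n_F\) a morphism from a variety. We say that \(Y\) is \emph{\(\epsilon\)-close} to \(W\) if for every \(y\in Y(F)\) there is a point \(w(y)\in W(C)\) within \(\epsilon\) of \(h(y)^\sharp\). We write \(H\) for \(h^*\cO(1)\). A statement holds \emph{for \(Y\) close enough to \(W\)} if there is an \(\epsilon\), independent of \(Y\), such that it holds whenever \(Y\) is \(\epsilon\)-close to \(W\).
\end{defn}

So \(W\) is approximable if, for every \(\epsilon\), some subvariety of \(\Pp^n_F\) of dimension \(\dim W\) is \(\epsilon\)-close to it. This is implied by the corresponding condition on adic spaces used in~\cite{Sch}.

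We choose coordinates for \(w(y)\) within \(\epsilon\) of those of \(h(y)^\sharp\). Given \(f\) and \(\delta\), Fact~\ref{scholze} then shows that for \(Y\) close enough to \(W\) and every \(y\in Y(F)\),
\begin{equation}
\label{dich}
\max\{|f(w(y))|,|f^\flat(h(y))|\}<\delta
\quad\text{or}\quad
\rv\, f(w(y))=\rv\, f^\flat(h(y)).
\end{equation}

\begin{lem}
\label{basic}
Let \(W\subseteq\Pp^n_C\) be a smooth variety of dimension \(m\).
\begin{enumerate}
\item Let \(P=(P_0,\ldots,P_N)\) be forms of degree \(d\) with no common zero on \(W\). There are forms \(g_i\) of some degree \(qd\) over \(F_1\) which, for \(Y\) close enough to \(W\), define a morphism \(\Psi:Y\to\Pp^N_F\). The reduction of \(\Psi(y)\) in \(\Pp^N(k)\) is obtained from that of \(P(w(y))\) by raising the coordinates to the power \(q\).
\item For \(Y\) close enough to \(W\), we have \(\dim h(Y)\leq m\).
\item If \(W\) is approximable, then for every \(\epsilon\) there is a smooth \(Y\), \(\epsilon\)-close to \(W\), such that \(\dim Y=\dim h(Y)=m\) and \(h(Y)\) is defined over \(F_1\).
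\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}
\item Choose \(\delta\) with \(\|P\|\geq\delta\) on \(W\), write \(P_i^\flat=g_i^{1/q}\) with a common \(q\), and apply~\eqref{dich}.

\item Apply (1) to \(m+1\) linear forms with no common zero on \(W\). The resulting morphism \(h(Y)\to\Pp^m_F\) is finite.

\item Let \(f_1,\ldots,f_s\) be equations for \(W\) and take \(\delta\) as in Fact~\ref{loj}. By Fact~\ref{scholze}, the set of \(z\) with \(\max_i|f_i(z^\sharp)|<\delta\) is definable in the valued field \(F\) with parameters in \(F_1\). It contains a closed subvariety of dimension \(m\), and once the number and degrees of its equations are fixed, this is a first-order statement. By Robinson's theorem~\cite{Rob}, \(F_1\) is an elementary substructure of \(F\), so there is such a subvariety defined over \(F_1\). Let \(Y\) be a smooth projective alteration of it~\cite{dJ}.\qedhere
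\end{enumerate}
\end{proof}

We will call any \(Y\) as in (3) an \emph{\(\epsilon\)-approximation} of \(W\).

\subsection{Line bundles}

A line bundle on \(W\) does not give a line bundle on \(Y\), since~\eqref{dich} transports only the leading terms of its transition functions. These leading terms are however enough to define a Chern class.

On the adic space \(Y^\ad\), let \(\cO^{\circ\circ}\) be the sheaf of topologically nilpotent functions and set
\[\cR=\bigl(\cO^\times/(1+\cO^{\circ\circ})\bigr)\otimes\Zz[1/p].\]
A section of \(\cR\) has a value in \(\RV\) at each \(F\)-point and, by the maximum principle, it is determined by these values. Recall also that inclusions between quasi-compact open sets can be checked on \(F\)-points. Since \(1+\cO^{\circ\circ}\) is uniquely \(\ell\)-divisible, the Kummer sequence yields exact sequences \(1\to\mu_{\ell^r}\to\cR\to\cR\to1\) on the \'etale site. As \(Y\) is proper, \(Y\) and \(Y^\ad\) have the same \'etale cohomology~\cite[Theorem~3.7.2]{Huber}. So every \(\cR\)-torsor has a Chern class in \(H^2(Y,\Zz_\ell(1))\), which is the usual one if the torsor comes from a line bundle.

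Let \(G\) be a form over \(C\) and \(\delta>0\). By~\eqref{dich}, for \(Y\) close enough to \(W\), the condition \(|G(w(y))|\geq\delta\) defines the \(F\)-points of a quasi-compact open set \(Y(G,\delta)\). Let \(u=P/G^a\) be a unit on \(W\setminus\{G=0\}\). Then \(|P|\) is bounded below on the part of \(W\) where \(|G|\geq\delta\). Hence, again by~\eqref{dich} and for \(Y\) close enough, \(y\mapsto\rv\,u(w(y))\) is a section of \(\cR\) over \(Y(G,\delta)\). It does not depend on the choice of \(w\).

Now let \(L\) be a line bundle on \(W\). Choose forms \(G_a\) with no common zero on \(W\), trivializations of \(L\) on the sets \(W\setminus\{G_a=0\}\), and \(\delta\) with \(\max_a|G_a|\geq\delta\) on \(W\). The sets \(Y(G_a,\delta)\) cover \(Y^\ad\), and the transition functions of \(L\) give a cocycle with values in \(\cR\). Any two systems of choices are contained in a third, so they yield isomorphic torsors for \(Y\) close enough to \(W\). We fix one system for each \(L\).

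\begin{defn}
We write \(L^\flat\) for this \(\cR\)-torsor and \(c(L)\in H^2(Y,\Zz_\ell(1))\) for its Chern class. For a divisor \(D\) on \(W\), we set \(c(D)=c(\cO(D))\).
\end{defn}

The class \(c(L)\) is compatible with pullback along any \(Y'\to Y\).

\begin{prop}
\label{chern}
Let \(L\) and \(L'\) be line bundles on \(W\). Each of the following holds for \(Y\) close enough to \(W\).
\begin{enumerate}
\item We have \(c(L\otimes L')=c(L)+c(L')\) and \(c(\cO(1))=c_1(H)\). If \(W'\subseteq W\) is a given smooth subvariety and \(Y\) is close enough to \(W'\), then \(c(L)=c(L|_{W'})\).
\item Let \(\delta>0\) and forms \(G_1,\ldots,G_s\) be given, such that \(L\) is trivial on \(W\setminus\{G_1=\cdots=G_s=0\}\). Then for every \(r\), the class \(c(L)\) modulo \(\ell^r\) vanishes on \(\bigcup_jY(G_j,\delta)\).
\item If \(L\) is globally generated and \(Y\) is a smooth curve, then the degree of \(c(L)\) is a non-negative rational number.
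\end{enumerate}
\end{prop}

\begin{proof}
The first item follows from the construction. For the second, include the \(G_j\) among the \(G_a\), with trivializations that agree on overlaps.

Let us prove the third. Take \(d\) large, and let \((s_j)\) generate \(L\) and \((s'_a)\) generate \(\cO(d)\otimes L^{-1}\). Let \(P_{aj}\) be forms restricting to \(s'_as_j\) on \(W\), and let \(\Psi\) be the morphism associated with them in Lemma~\ref{basic}(1). By the semistable reduction theorem~\cite{BL}, \(\Psi\) extends to some semistable model \(\mathcal{Y}\) of \(Y\) over \(\cO_F\). The matrix \((P_{aj})\) has rank one on \(W\), so the special fiber \(\mathcal{Y}_k\) is sent into the Segre variety. Let \(\overline{L}\) be the pullback to \(\mathcal{Y}_k\) of \(\cO(1)\) from the factor whose coordinates are indexed by \(j\).

A unit on an open subset of \(\mathcal{Y}_k\) determines a section of \(\cR\) on its preimage in \(Y^\ad\). Hence \(\overline{L}\) determines an \(\cR\)-torsor. Its transition functions are the \(\rv(s_i/s_j)^q\), so this torsor is \((L^\flat)^q\). On the other hand, \(\overline{L}\) is globally generated, so it is the line bundle of an effective divisor supported at smooth points of \(\mathcal{Y}_k\). Lifting these points to sections of \(\mathcal{Y}\), we find an effective divisor \(B\) on \(Y\) such that \((L^\flat)^q\) is induced by \(\cO(B)\). Thus \(q\deg c(L)=\deg B\).
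\end{proof}

\begin{lem}
\label{positive}
Let \(D\) be a non-zero effective divisor on \(W\) and let \(m=\dim W\). If \(Y\) is smooth, close enough to \(W\), and \(\dim Y=\dim h(Y)=m\), then \(H^{m-1}\cdot c(D)\) is a positive rational number.
\end{lem}

\begin{proof}
Choose linear forms \(l_1,\ldots,l_{m-1}\) that cut out a smooth irreducible curve \(W_1\) on \(W\). As \(D\cdot W_1>0\), the bundle \(\cO(aD)\otimes\cO(-1)\) is globally generated on \(W_1\) for some \(a>0\). Write \(l_i^\flat=g_i^{1/q}\), for a small \(\delta\). After a small general perturbation of the \(g_i\), their zero divisors on \(Y\) meet properly, in an effective \(1\)-cycle of class \(q^{m-1}H^{m-1}\). By~\eqref{dich} and Fact~\ref{loj}, its components are as close to \(W_1\) as we wish. Applying Proposition~\ref{chern} to their normalizations, we see that \(aH^{m-1}\cdot c(D)-H^m\) is rational and non-negative. Finally, \(H^m>0\).
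\end{proof}

\section{Exceptional divisors}
\label{sec:exc}

In this section, \(W\subseteq\Pp^n_C\) is a smooth variety of dimension \(m\geq3\) and \(D\subseteq W\) is an exceptional divisor. We will show that the part of an approximation which lies near \(D\) is proper and generically finite over an affinoid. Artin vanishing will then force it to contain divisors.

\subsection{Contractions}

We begin by choosing coordinates in which a neighborhood of \(D\) reduces into the total space of a negative line bundle.

\begin{lem}
\label{coords}
Let \(\eta>0\). There are tuples of forms \(A=(A_0,\ldots,A_r)\) and \(B=(B_0,\ldots,B_s)\), all of the same degree, and a closed subscheme \(\Ll\) of the open set \(\{(a:b)\in\Pp^{r+s+1}_k : a\neq0\}\), with the following properties.
\begin{enumerate}
\item The common zero set of \(B\) on \(W\) is \(D\), and \(A\) has no common zero on \(D\).
\item If \(w\in W(C)\) and \(\|B(w)\|\leq\|A(w)\|\), then \(w\) lies within \(\eta\) of \(D\) and the reduction of \((A(w):B(w))\) lies in \(\Ll\).
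\item There is a proper morphism from \(\Ll\) to an affine space whose fiber over the origin has dimension \(m-1\) and whose other fibers are finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let \(N\) be the conormal bundle of \(D\). For large \(i\), the bundles \(\cO_D(i)\otimes N^{-1}\) and \(N^i\otimes\cO_D(-1)\) are ample. Embed \(D\) in a product of two projective spaces using their \(j\)-th powers, for large \(j\). Let \(\mathcal{D}\) be the closure of \(D\) over \(\cO_C\), and let \(\mathcal{L}_1,\mathcal{L}_2\) be the two tautological bundles. Then
\[\mathcal{H}=\mathcal{L}_1^i\otimes\mathcal{L}_2\quad\text{and}\quad\mathcal{N}=\mathcal{L}_1\otimes\mathcal{L}_2^i\]
are both ample on \(\mathcal{D}\). They extend \(\cO_D(\nu)\) and \(N^\nu\), where \(\nu=j(i^2-1)\).

Let \(d=\nu e\) with \(e\) large. By Serre vanishing, we may choose forms \(A\) of degree \(d\) whose restrictions to \(D\) are sections of \(\mathcal{H}^e\) defining a closed immersion of \(\mathcal{D}\). We may also choose forms \(B\) of degree \(d\) which are sections of \(\cO_W(d)(-\nu D)\) and whose restrictions to \(D\) are sections of \(\mathcal{H}^e\otimes\mathcal{N}\) generating that bundle. Adding further sections, multiplied by small constants, we arrange that \(B\) generates \(\cO_W(d)(-\nu D)\) on all of \(W\). This gives (1), and \(B\) defines a morphism \(W\to\Pp^s_C\).

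Let \(\overline{D}\) be the reduced special fiber of \(\mathcal{D}\), and let \(\alpha:\overline{D}\to\Pp^r_k\) and \(\beta:\overline{D}\to\Pp^s_k\) be the morphisms induced by \(A\) and \(B\). Let \(\Ll\) consist of the points \((a:b)\) such that, for some \(x\in\overline{D}\), the vector \(a\) spans the line \(\alpha(x)\) and \(b\) lies on the line \(\beta(x)\). Such a point amounts to a linear map from the first line to the second. As \(\alpha\) is a closed immersion, \(\Ll\) is the total space of \(\mathcal{N}^{-1}\) over \(\overline{D}\). The sections of a very ample power of \(\mathcal{N}\) are functions on \(\Ll\). They define a proper morphism which contracts the zero section to the origin and is finite elsewhere. This is (3).

Finally, multiply \(B\) by a constant of large norm. By Fact~\ref{loj}, any \(w\) with \(\|B(w)\|\leq\|A(w)\|\) is then as close as we wish to a point of \(D\). The maps to \(\Pp^r\) and \(\Pp^s\) are uniformly continuous near \(D\), so they have the same reductions at \(w\) as at that point. This gives (2).
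\end{proof}

The functions in (3) need not lift to an approximation, but suitable polynomials in them do.

\begin{lem}
\label{lift}
Let \(\cO_0\) be a complete discrete valuation ring with residue field \(k\), and let \(\mathcal{U}\) be a flat separated formal scheme of finite type over \(\cO_0\), with special fiber \(U_0\). Let \(\overline{g}:U_0\to\Aa^N_k\) be proper, with finite fibers away from the origin. Then there is a proper morphism \(g:\mathcal{U}\to\Spf\cO_0\langle X_1,\ldots,X_N\rangle\) whose special fiber is \(\overline{g}\) followed by a finite morphism.
\end{lem}

\begin{proof}
Let \(\varpi\) be a uniformizer. The module \(H^1(U_0,\cO)\) is finitely generated over \(k[X_1,\ldots,X_N]\) and supported at the origin, so it has finite dimension over \(k\). Hence so does its subspace \(H^1(\mathcal{U},\cO)/\varpi\).

Fix a finite affine cover of \(\mathcal{U}\), and \v{C}ech cocycles \(z_1,\ldots,z_a\) lifting a basis of this subspace. Every cocycle is the sum of a combination of the \(z_i\), a coboundary, and \(\varpi\) times a cocycle. The \v{C}ech complex is \(\varpi\)-adically complete, so iterating shows that the \(z_i\) generate \(H^1(\mathcal{U},\cO)\). The cokernel of \(H^0(\mathcal{U},\cO)\to H^0(U_0,\cO)\) is the kernel of \(\varpi\) on \(H^1(\mathcal{U},\cO)\), and therefore has finite dimension.

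For each coordinate \(\overline{g}_i\), some non-constant polynomial in \(\overline{g}_i\) thus lifts to a function \(g_i\) on \(\mathcal{U}\). The morphism \(g=(g_i)\) has the required special fiber. It is proper because its special fiber is.
\end{proof}

\subsection{Persistence}

We use the following form of Artin vanishing.

\begin{fact}[{\cite[Theorem~7.3]{BM}}]
\label{artin}
Let \(R\) be an affinoid \(F\)-algebra and \(\mathcal{F}\) an \(\ell\)-power torsion \'etale sheaf on \(\Spec R\). Then \(H^i(\Spec R,\mathcal{F})=0\) for \(i>\dim R\).
\end{fact}

\begin{lem}
\label{top}
Let \(R\) be an affinoid \(F\)-algebra and \(g:T\to\Spec R\) a projective morphism. Assume that \(T\) has pure dimension \(m\geq3\) and that \(g\) is quasi-finite on a dense open set. Then the fibers of \(g\) have only finitely many irreducible components \(E_j\) of dimension \(m-1\), and they lie over closed points. For \(\Lambda=\Zz/\ell^r\), the restriction map
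\[H^{2m-2}(T,\Lambda)\longrightarrow\bigoplus_jH^{2m-2}(E_j,\Lambda)\]
is injective.
\end{lem}

\begin{proof}
The locus where \(g\) is not quasi-finite has dimension at most \(m-1\). So, for \(e\geq1\), the closed set over which the fibers have dimension at least \(e\) has dimension at most \(m-1-e\). Taking \(e=m-1\) gives the first assertion. By proper base change, \(R^bg_*\Lambda\) is supported in dimension at most \(m-1-b/2\) when \(b>0\), and in dimension at most \(m\) when \(b=0\).

Suppose that \(a+b=2m-2\) and \(H^a(\Spec R,R^bg_*\Lambda)\neq0\), and apply Fact~\ref{artin} to the support. If \(b=0\), we get \(2m-2\leq m\), which is false. If \(b>0\), we get \(2m-2-b\leq m-1-b/2\), so that \(b=2m-2\). By the Leray spectral sequence, \(H^{2m-2}(T,\Lambda)\) thus embeds in \(H^0(\Spec R,R^{2m-2}g_*\Lambda)\), which is the direct sum above.
\end{proof}

\begin{thm}
\label{persist}
For every \(\eta>0\) there is an \(\epsilon>0\) such that every \(\epsilon\)-approximation \(Y\) of \(W\) carries an effective \(\Qq\)-divisor \(\Delta\) whose components are \(\eta\)-close to \(D\) and whose class in \(H^2(Y,\Qq_\ell(1))\) is \(c(D)\).
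\end{thm}

\begin{proof}
Some power of the conormal bundle of \(D\) is globally generated. Shrinking \(\eta\), we may therefore assume by Proposition~\ref{chern} that
\begin{equation}
\label{neg}
\deg c(D)|_\Gamma\in\Qq_{\leq0}\quad\text{for every curve \(\Gamma\) which is \(\eta\)-close to \(D\).}
\end{equation}
Take \(A\) and \(B\) as in Lemma~\ref{coords}, and let \(\epsilon\leq\eta\) be small. Let \(\Psi=(a:b)\) be the morphism on \(Y\) which Lemma~\ref{basic}(1) associates with \((A,B)\). The quasi-compact open sets
\[U=\{\|b\|\leq\|a\|\}\quad\text{and}\quad U'=\{\|a\|\leq\|b\|\}\]
cover \(Y^\ad\). For \(y\in U(F)\) we have \(\|B(w(y))\|\leq\|A(w(y))\|\), so any subvariety of \(Y\) contained in \(U\) is \(\eta\)-close to \(D\). For \(y\in U'(F)\), the norm \(\|B(w(y))\|\) is bounded below by a constant independent of \(Y\). Since \(\cO(D)\) is trivial away from \(D\), Proposition~\ref{chern}(2) shows that \(c(D)\) vanishes on \(U'\) modulo every power of \(\ell\).

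\emph{Step 1: contracting \(U\).} The variety \(Z=\Psi(Y)\) has dimension \(m\) and is defined over a finite extension of \(k((t))\). Let \(\cO_0\) be the valuation ring of this extension and \(\mathcal{Z}\) the closure of \(Z\) over \(\cO_0\). Let \(U_0\) be the open part of its special fiber where \(a\neq0\), and let \(\mathcal{U}\) be the corresponding open formal subscheme of the completion of \(\mathcal{Z}\).

Every closed point of \(U_0\) is the reduction of some \(\Psi(y)\). By Lemmas~\ref{basic}(1) and~\ref{coords}(2), the reduced scheme underlying \(U_0\) is thus closed in a Frobenius conjugate of \(\Ll\). Restrict the functions of Lemma~\ref{coords}(3) to it. Their \(p^i\)-th powers extend to \(U_0\) for large \(i\), so Lemma~\ref{lift} applies. We obtain a proper morphism \(g:\mathcal{U}\to\Spf R_0\), where \(R_0=\cO_0\langle X_1,\ldots,X_N\rangle\). Its special fiber is quasi-finite outside a closed set of dimension at most \(m-1\).

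The graph of \(g\) is a closed formal subscheme of the completion of \(\mathcal{Z}\times_{\cO_0}\Spec R_0\). By Grothendieck's existence theorem, it is the completion of a closed subscheme \(\mathcal{T}\). The locus where \(\mathcal{T}\to\Spec R_0\) is not quasi-finite is closed and has special fiber of dimension at most \(m-1\). So its generic fiber has dimension at most \(m-1\) too.

Let \(R=F\langle X_1,\ldots,X_N\rangle\) and let \(T\subseteq Y\times_F\Spec R\) be the pullback of \(\mathcal{T}\). The projection to \(Y\) identifies the analytification of \(T\) with \(U\). In particular, \(T\) is regular of pure dimension \(m\). As \(Y\to Z\) is generically finite, the projective morphism \(g:T\to\Spec R\) is quasi-finite on a dense open set. Let \(E_j\) be as in Lemma~\ref{top}. These are prime divisors of \(Y\) contained in \(U\).

\emph{Step 2: the class \(c(D)\) is a combination of the \(E_j\).} Suppose that \(\xi\in H^{2m-2}(Y,\Zz_\ell(m-1))\) has degree zero on every \(E_j\). By Lemma~\ref{top}, its reduction modulo \(\ell^r\) vanishes on \(T\), hence on \(U\). Since \(c(D)\) vanishes on \(U'\) and the two open sets cover \(Y^\ad\), the cup product \(\xi\cdot c(D)\) is zero modulo \(\ell^r\). This holds for all \(r\), so \(\xi\cdot c(D)=0\). By Poincar\'e duality,
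\[c(D)=\sum_jc_j[E_j]\quad\text{for some }c_j\in\Qq_\ell.\]

\emph{Step 3: the \(c_j\) are rational and non-negative.} Let \(M\) be very ample on \(Y\) and set \(Q_{ij}=M^{m-2}\cdot E_i\cdot E_j\). For \(i\neq j\), this number is positive if \(E_i\) meets \(E_j\), and zero otherwise. Choose \(\phi\in R\) which vanishes at the points \(g(E_j)\) but on no component of \(T\). Write its divisor on \(T\) as \(\sum_jm_jE_j+J\), where \(m_j>0\) and \(J\) is effective and contains no \(E_j\).

Then \(J\) meets every connected component of \(\bigcup_jE_j\). Indeed, a component which missed \(J\) would be contracted, in the Stein factorization of \(g\), to an isolated zero of \(\phi\) on a scheme of pure dimension \(m>1\). It follows that
\[\sum_jQ_{ij}m_j=-M^{m-2}\cdot E_i\cdot J\leq0\]
for all \(i\), with strict inequality for some \(i\) in each connected component. As in~\cite{Mumford}, this implies that \(Q\) is negative definite and that \(-Q^{-1}\) has non-negative entries. Now \(\sum_jQ_{ij}c_j=M^{m-2}\cdot E_i\cdot c(D)\) is a non-positive rational number by~\eqref{neg}. So the \(c_j\) are rational and non-negative, and we take \(\Delta=\sum_jc_jE_j\).
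\end{proof}

\begin{cor}
\label{inherit}
If \(\epsilon\) is small enough, then \(\Delta\) has a component \(E\) with \(\dim h(E)=m-1\). In particular, if \(W\) is approximable, then so is \(D\).
\end{cor}

\begin{proof}
By Lemma~\ref{positive}, \(H^{m-1}\cdot\Delta>0\).
\end{proof}

\section{A configuration of curves}
\label{sec:config}

Let \(X_0\subseteq(\Pp^1)^3\) be the closure of the torus \(\{u_1u_2u_3=1\}\), in characteristic zero. It is the blow-up of \(\Pp^2\) at three points, and its boundary is the hexagon of \((-1)\)-curves
\[B_{ij}=\{u_i=0,\ u_j=\infty\},\qquad i\neq j.\]
Let \(X\) be the blow-up of \(X_0\) at the \(p^2\) points \(\zeta=(\zeta_1,\zeta_2,\zeta_3)\) of the torus whose coordinates lie in the group \(\mu_p\) of \(p\)-th roots of unity. Let \(E_\zeta\) be the exceptional curves. For \(z\in\mu_p\), let \(L^i_z\) be the strict transform of \(\{u_i=z\}\).

We write \(\cC\) for the set of all the curves \(B_{ij}\), \(E_\zeta\) and \(L^i_z\). They are smooth and rational, of self-intersection \(-1\), \(-1\) and \(-p\) respectively. They form a simple normal crossings divisor, any two of them meet in at most one point, and they generate \(\Pic X\). For \(\{i,j,l\}=\{1,2,3\}\), the fibers of \(u_i:X\to\Pp^1\) over \(0\), \(\infty\) and \(z\in\mu_p\) are
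\[F^i_0=B_{ij}+B_{il},\qquad F^i_\infty=B_{ji}+B_{li},\qquad F^i_z=L^i_z+\sum_{\zeta_i=z}E_\zeta.\]

\begin{defn}
\label{real}
A \emph{realization} of \(\cC\) on a smooth surface \(S\) over \(F\) is an additive map \(G\mapsto\Gamma(G)\), from divisors supported on \(\cC\) to \(\Qq\)-divisors on \(S\), such that:
\begin{enumerate}
\item \(\Gamma(K)\) is effective for every \(K\in\cC\), and disjoint curves are sent to divisors with disjoint supports;
\item if \(G\) is principal, then \(\Gamma(G)\) is numerically trivial;
\item there is a \(G_0\) such that \(\Gamma(G_0)\cdot\Gamma(K)>0\) for every \(K\in\cC\).
\end{enumerate}
\end{defn}

We will show that there are no realizations. We first need two lemmas. We say that a line bundle is torsion on a curve if its pullback to the normalization of that curve is torsion.

\begin{lem}
\label{alb}
Let \(\Phi\) be a non-zero effective divisor on a smooth surface \(S\), with \(\Phi^2=0\). Let \(\tau\) be a numerically trivial line bundle which is torsion on every component of \(\Phi\), and let \(\Theta\subseteq S\) be a curve.
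\begin{enumerate}
\item If \(\Phi\cdot\Theta=0\), then \(\tau\) is torsion on \(\Theta\).
\item If \(\Phi\cdot\Theta>0\) and \(\tau\) is torsion on \(\Theta\), then \(\tau\) is torsion.
\end{enumerate}
\end{lem}

\begin{proof}
Let \(P\subseteq\Pic^0S\) be the largest abelian subvariety which pulls back trivially to the normalizations of the components of \(\Phi\) and, in case (2), of \(\Theta\). Some power of \(\tau\) lies in \(P\). The Albanese map induces a morphism \(\alpha:S\to P^\vee\), which contracts a curve if and only if \(P\) pulls back trivially to its normalization. Let \(M\) be the pullback of an ample class by \(\alpha\). Then \(M^2\geq0\) and \(M\cdot\Phi=0\). By the Hodge index theorem, \(M\) is numerically a multiple of \(\Phi\).

In case (1), it follows that \(\alpha\) contracts \(\Theta\), which gives the claim. In case (2), we have \(M\cdot\Theta=0\), so \(M\) is numerically trivial. Then \(\alpha\) is constant and \(P=0\).
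\end{proof}

\begin{lem}
\label{irred}
For \(i=1,2,3\), let \(x_i\) be a non-constant rational function on a smooth curve \(R_i\) over \(F\), and let \(R_i^\circ\) be the set where \(x_i\neq0,\infty\). Assume that there is no \(N>1\) for which \(x_1\) and \(x_2\) are both \(N\)-th powers. Then the surface \(\{x_1x_2x_3=1\}\subseteq R_1^\circ\times R_2^\circ\times R_3^\circ\) is irreducible.
\end{lem}

\begin{proof}
Let \(R\) be the smooth curve whose function field is the algebraic closure of \(F(x_1x_2)\) in \(F(R_1\times R_2)\). Write \(x_1x_2=\theta\circ\xi\), with \(\xi:R_1\times R_2\dashrightarrow R\) and \(\theta:R\to\Pp^1\) finite. Then \(\xi\) has the same indeterminacy set \(I\) as \(x_1x_2\), consisting of the points where a zero of one factor meets a pole of the other. As \(I\) is not empty, \(R\cong\Pp^1\). So \(\xi\) is a pencil, and takes every value along some curve.

The zero set of \(x_1x_2\) in the complement of \(I\) is connected, since each of its vertical components meets each of its horizontal components. So \(\theta^{-1}(0)\) is a single point, and similarly so is \(\theta^{-1}(\infty)\). In a suitable coordinate on \(R\), we therefore have \(x_1x_2=\xi^N\) with \(N=\deg\theta\). Restricting to a general horizontal curve and a general vertical curve shows that \(x_1\) and \(x_2\) are \(N\)-th powers. So \(N=1\).

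It follows that the flat morphism \(x_1x_2:R_1^\circ\times R_2^\circ\to\mathbb{G}_m\) has geometrically irreducible generic fiber. Our surface is its base change to \(R_3^\circ\). It is flat over \(R_3^\circ\) with irreducible generic fiber, and hence irreducible.
\end{proof}

\begin{prop}
\label{noreal}
No smooth surface over \(F\) carries a realization of \(\cC\).
\end{prop}

\begin{proof}
Let \(\Gamma\) be a realization on \(S\). We are free to multiply it by a positive integer, so we may assume that it takes values in integral divisors. By condition (3), no \(\Gamma(K)\) is zero. Set \(\Phi^i_z=\Gamma(F^i_z)\) for \(z\in\{0,\infty\}\cup\mu_p\). For fixed \(i\), these effective divisors are pairwise disjoint and have the same numerical class \(\Phi^i\). This class is therefore nef, with \((\Phi^i)^2=0\).

\emph{Step 1: intersection numbers.} Let \(\{i,j,l\}=\{1,2,3\}\). The group \(\Pic X\otimes\Qq\) is spanned by \(F^i_1\), \(F^j_1\), \(F^l_1\), \(B_{ji}\) and the \(E_\zeta\). All of these except \(F^l_1\) are disjoint from \(B_{ij}\). Expressing \(G_0\) in terms of them, we see from condition (3) that \(\Phi^l\cdot\Gamma(B_{ij})\neq0\). As \(\Phi^l\) is nef and \(B_{ij}\) is a component of \(F^i_0\),
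\begin{equation}
\label{pos}
\Phi^l\cdot\Phi^i\geq\Phi^l\cdot\Gamma(B_{ij})>0.
\end{equation}

\emph{Step 2: three functions.} The line bundles \(\tau_i=\cO(\Phi^i_0-\Phi^i_\infty)\) are numerically trivial, and \(\tau_i\) is trivial on \(\Phi^i_1\). Since \(u_1u_2u_3=1\), we have an equality of divisors
\[\sum_i(\Phi^i_0-\Phi^i_\infty)=0.\]
By~\eqref{pos}, some component \(\Theta\) of \(\Gamma(B_{ij})\) has \(\Phi^l\cdot\Theta>0\). It is disjoint from \(\Phi^i_1\) and \(\Phi^j_1\). By Lemma~\ref{alb}(1), \(\tau_i\) and \(\tau_j\) are torsion on \(\Theta\), and hence so is \(\tau_l\). By Lemma~\ref{alb}(2), \(\tau_l\) is torsion.

This holds for each \(l\). After multiplying \(\Gamma\) by an integer once more, we find rational functions \(x_i\) on \(S\) with divisors \(\Phi^i_0-\Phi^i_\infty\) and with \(x_1x_2x_3=1\). Each \(x_i\) is a morphism to \(\Pp^1\). Let \(f_i:S\to R_i\) be its Stein factorization, and view \(x_i\) as a function on \(R_i\). If \(x_1\) and \(x_2\) are both \(N\)-th powers, then \(x_3\) is an \(N\)-th power in \(F(S)\). It is then one in \(F(R_3)\), which is algebraically closed in \(F(S)\). Extracting roots, we may thus assume that Lemma~\ref{irred} applies.

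By~\eqref{pos}, the image of \((f_1,f_2,f_3)\) is a closed surface in \(R_1\times R_2\times R_3\). Its part in \(R_1^\circ\times R_2^\circ\times R_3^\circ\) lies in the irreducible surface of Lemma~\ref{irred}, and so is equal to it. In other words:
\begin{itemize}
\item[(\(*\))] if \(r_i\in R_i^\circ\) and \(x_1(r_1)x_2(r_2)x_3(r_3)=1\), then there is a point \(s\in S\) with \(f_i(s)=r_i\) for all \(i\).
\end{itemize}

\emph{Step 3: incidences.} Let \(z\in\mu_p\). The divisor \(\Phi^i_z\) is disjoint from \(\Phi^i_0\) and \(\Phi^i_\infty\), so it lies in fibers of \(f_i\) over \(R_i^\circ\). It has square zero, so by Zariski's lemma its support is a union of full fibers. Write this support as \(f_i^{-1}(A^i_z)\). For fixed \(i\), the sets \(A^i_z\subseteq R_i^\circ\) are finite, non-empty and pairwise disjoint.

Let \(\zeta\in\mu_p^3\) with \(\zeta_1\zeta_2\zeta_3=1\). On \(X\), a component of \(F^i_{\zeta_i}\) can meet a component of \(F^j_{\zeta_j}\) only if one of the two is \(E_\zeta\). By condition (1), any point of \(\Phi^i_{\zeta_i}\cap\Phi^j_{\zeta_j}\) lies on \(\Gamma(E_\zeta)\), and hence on \(\Phi^l_{\zeta_l}\). Together with (\(*\)), this gives:
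\begin{itemize}
\item[(\(**\))] if \(x_1(r_1)x_2(r_2)x_3(r_3)=1\) and \(r_i\in A^i_{\zeta_i}\) for two of the indices \(i\), then the same holds for the third.
\end{itemize}

\emph{Step 4: a root of unity.} Fix \(z\neq1\) in \(\mu_p\), and points \(r\in A^1_z\) and \(r'\in A^1_1\). Set \(\lambda=x_1(r)/x_1(r')\in F^\times\). We claim that if \(r_2\in A^2_y\) and \(x_2(r_2')=\lambda x_2(r_2)\), then \(r_2'\in A^2_{zy}\). Indeed, choose \(r_3\) with \(x_1(r)x_2(r_2)x_3(r_3)=1\). By (\(**\)), we have \(r_3\in A^3_{(zy)^{-1}}\). Since \(x_1(r')x_2(r_2')x_3(r_3)=1\) as well, a second use of (\(**\)) proves the claim.

Now fix \(r_2\in A^2_1\). By induction on \(e\geq1\), every point of \(R_2\) at which \(x_2\) takes the value \(\lambda^ex_2(r_2)\) lies in \(A^2_{z^e}\). As the sets \(A^2_y\) are finite, \(\lambda\) is a root of unity. Its order \(e\) is prime to \(p\), because \(F\) has characteristic \(p\). For this \(e\), we find that \(r_2\in A^2_{z^e}\cap A^2_1\). But \(z^e\neq1\), so these sets are disjoint, a contradiction.
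\end{proof}

\section{Consequences}
\label{sec:cons}

\subsection{Threefolds}

To combine the last two sections, we need a threefold in which \(X\) is an exceptional divisor and the curves of \(\cC\) are cut out by other exceptional divisors. We will use the following two observations repeatedly. Blowing up a smooth divisor \(G\) of a smooth divisor \(D\) leaves the strict transform of \(D\) isomorphic to \(D\), and twists its conormal bundle by \(\cO(G)\). If two smooth surfaces \(D\) and \(D'\) in a threefold meet transversally along a curve \(K\), then \(D\cdot K\) is the self-intersection of \(K\) in \(D'\). We also need Artin's contractibility criterion, in the following special case.

\begin{fact}[{\cite[Theorem~2.3]{Art62}, \cite[Theorem~3]{Art66}}]
\label{contract}
Consider a tree of smooth rational curves, crossing normally on a smooth projective surface. Assume that each curve \(K\) of the tree meets fewer than \(-K^2\) of the others. Then the tree can be contracted to a point on a normal projective surface.
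\end{fact}

\begin{prop}
\label{build}
Let \(V\) be a smooth threefold over an algebraically closed field of characteristic zero and let \(v\) be a closed point of \(V\). There is a sequence of blow-ups \(W\to V\), along smooth centers over \(v\), such that \(W\) contains \(X\) as an exceptional divisor, together with exceptional divisors \(D_K\neq X\), for \(K\in\cC\), satisfying \(D_K|_X=K\).
\end{prop}

\begin{proof}
We keep the same names for strict transforms. Blow up \(v\), and then blow up points of the exceptional plane until it becomes \(X\). Next, blow up a smooth, sufficiently ample curve of \(X\). Finally, blow up the curves \(K\in\cC\) one after the other, as curves on \(X\), and let \(D_K\) be the resulting divisors. By the choice of the ample curve, we may assume that the conormal bundle of \(X\) is now ample, and of degree greater than \(|\cC|\) on each \(K\). All further centers will be disjoint from \(X\).

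At this point \(X+\sum_KD_K\) has simple normal crossings and \(D_K|_X=K\). If \(K\) and \(K'\) are disjoint, then so are \(D_K\) and \(D_{K'}\). If they meet, then \(D_K\cap D_{K'}\) is a smooth rational curve \(f_{KK'}\) lying over their intersection point. It is an exceptional curve in one of the two surfaces and a fiber of the ruling in the other, so its self-intersection is at most \(0\) in both. The other components thus cut out on \(D_K\) a tree \(\Theta_K\), made of \(K\) and the pairwise disjoint curves \(f_{KK'}\). In \(D_K\), we have \(K^2=X\cdot K<-|\cC|\).

By Fact~\ref{contract}, we can contract \(K\) in \(D_K\). Pulling back a general, sufficiently ample curve, we obtain a smooth curve \(G_K\subseteq D_K\) which misses \(K\) and meets each \(f_{KK'}\) transversally in at least two points. For general choices the \(G_K\) are pairwise disjoint. Blow them all up. The effect of \(G_K\) on \(D_{K'}\) is to blow up the points of \(G_K\cap f_{KK'}\). So each \(f_{KK'}\) now has self-intersection at most \(-2\) in both surfaces containing it.

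Fact~\ref{contract} now applies to the whole tree \(\Theta_K\subseteq D_K\). Each curve of \(\Theta_K\) has negative self-intersection in the other surface containing it, so the conormal bundle of \(D_K\) has positive degree on it. This bundle is thus relatively ample for the contraction of \(\Theta_K\). Let \(G'_K\subseteq D_K\) be the pullback of a general, sufficiently ample curve on the contracted surface. It is smooth and misses all the other components. Blowing it up makes the conormal bundle of \(D_K\) ample and affects neither \(X\) nor the other \(D_{K'}\). Doing so for each \(K\) gives \(W\).
\end{proof}

\begin{thm}
\label{three}
Let \(W\) be a threefold over \(C\) as in Proposition~\ref{build}. Then \(W\) is not approximable in any projective embedding.
\end{thm}

\begin{proof}
Suppose that \(W\subseteq\Pp^n_C\) is approximable. Choose \(\eta\) so small that the following hold.
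\begin{itemize}
\item If \(K,K'\in\cC\) are disjoint, then no point lies within \(\eta\) of both \(D_K\) and \(D_{K'}\).
\item A variety which is \(\eta\)-close to both \(X\) and \(D_K\) has image of dimension at most one in \(\Pp^n_F\).
\item On any variety which is \(\eta\)-close to \(X\), we have \(c(D_K)=c(K)\), and the map \(K\mapsto c(K)\) extends to a homomorphism on \(\Pic X\) sending \(\cO_X(1)\) to \(c_1(H)\).
\item On any smooth surface \(\eta\)-close to \(X\) whose image in \(\Pp^n_F\) is a surface, \(H\cdot c(K)>0\) for all \(K\in\cC\).
\end{itemize}
The first two conditions can be met by Fact~\ref{loj} and Lemma~\ref{basic}(2). The third involves only finitely many relations, so it can be met by Proposition~\ref{chern}(1). The fourth is Lemma~\ref{positive}.

Let \(Y\) be an \(\epsilon\)-approximation of \(W\), with \(\epsilon\) small enough for Theorem~\ref{persist} and Corollary~\ref{inherit} to apply to \(X\) and to every \(D_K\). We obtain a prime divisor \(E\subseteq Y\) which is \(\eta\)-close to \(X\), with \(\dim h(E)=2\). We also obtain effective \(\Qq\)-divisors \(\Delta_K\) of class \(c(D_K)\) which are \(\eta\)-close to \(D_K\). By the second condition, \(E\) is not a component of any \(\Delta_K\).

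Let \(S\to E\) be a resolution of singularities and let \(\Gamma(K)\) be the pullback of \(\Delta_K\) to \(S\). This is an effective \(\Qq\)-divisor of class \(c(K)\). The first, third and fourth conditions give conditions (1), (2) and (3) of Definition~\ref{real}, where \(G_0\) is any divisor supported on \(\cC\) in the class of \(\cO_X(1)\). So \(\Gamma\) is a realization of \(\cC\), contradicting Proposition~\ref{noreal}.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on \(m=\dim V\). For \(m=3\), this is Proposition~\ref{build} and Theorem~\ref{three}. Let \(m>3\), and let \(W'\to\Pp^{m-1}\) be a sequence of blow-ups given by the induction hypothesis.

Blow up \(v\) and identify the new divisor with \(\Pp^{m-1}\). Then blow up, in the ambient variety, the successive centers of \(W'\to\Pp^{m-1}\). The strict transform of the divisor is \(W'\). Blowing up a smooth, sufficiently ample divisor of \(W'\), we obtain a variety \(W\) in which \(W'\) is exceptional. If \(W\) were approximable in some embedding, then by Corollary~\ref{inherit} so would be \(W'\), which it is not.

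All the constructions can be carried out over \(\overline{\Qq}\) when \(V\) and \(v\) are defined there.
\end{proof}

\subsection{Rational varieties}

Taking \(V=\Pp^m\), we obtain the following.

\begin{cor}
For every prime \(p\) and every \(m\geq3\), there is a smooth projective rational variety of dimension \(m\), defined over a number field, which is not approximable over \(\mathbb{C}_p\) in any projective embedding.
\end{cor}

In fact, every birational type enters into the approximation problem for rational varieties.

\begin{cor}
Let \(X'\) be a variety of dimension \(d\geq2\) over \(C\). There are a smooth rational variety \(W\) of dimension \(d+1\) and a smooth divisor \(D\subseteq W\), birational to \(X'\), such that \(D\) is approximable in every embedding of \(W\) in which \(W\) is.
\end{cor}

\begin{proof}
The variety \(X'\) is birational to a hypersurface in \(\Pp^{d+1}\). Take an embedded resolution of this hypersurface, and blow up a smooth, sufficiently ample divisor of its strict transform \(D\). Then \(D\) is exceptional, and Corollary~\ref{inherit} applies.
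\end{proof}

\begin{rem}
For \(V=\Pp^3\), the threefold \(W\) is obtained by blowing up points and curves. Its cohomology is therefore built from that of curves, and it satisfies the weight monodromy conjecture. So approximability is a strictly stronger property than that conjecture, even for rational varieties. Since \(\Pp^3\) is approximable, we also see that approximability is not a birational invariant of smooth varieties.
\end{rem}

\end{document}
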